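\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\WG}{\widetilde{\mathcal G}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\J}{\mathbf J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sub}{\subseteq}

\title[Non-Noetherian rings of definable smooth functions]{Expansions of the real field whose rings of smooth functions are not Noetherian}
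\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a polynomially bounded o-minimal expansion of the real field, in fact a reduct of $\R_{an}$, whose ring of germs of definable smooth functions at $0\in\R^3$ is not Noetherian and has infinite Krull dimension. The ideal of the germs vanishing on the curve $(s^4,s^6,s^7)$ is not finitely generated, and for this one restricted analytic function is enough.

These conclusions persist after adding $2^\Z$. In polynomially bounded o-minimal structures, three is the least possible number of variables. We also construct a quasianalytic Denjoy--Carleman class whose ring of germs in two variables is not Noetherian.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how much of the algebra of Nash functions is shared by the smooth functions definable in a tame expansion of the real field $\overline\R$. Eleftheriou and Savatovsky \cite{ES} proved that in $\la\overline\R,2^\Z\ra$, and in every expansion with their decomposition and dimension properties, a definable smooth function on an open semialgebraic set is Nash. Related results appear in \cite{ES2,Sav}. The proof in \cite{ES} passes to Zariski closures, and an example given there shows that the analogous statement over $\R_{an}$ is false. For structures that do have new smooth functions one would like a substitute for this algebraic geometry. The first thing to ask is whether the local rings are Noetherian.

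\begin{defn}
For an expansion $\cR$ of $\overline\R$, let $\D_n(\cR)$ be the local ring of germs at $0\in\R^n$ of functions that are definable in $\cR$ and smooth on a neighborhood of $0$.
\end{defn}

The ring $\D_n(\cR)$ is Noetherian for $\overline\R$ and $\R_{an}$, and, by \cite{ES}, for $\la\overline\R,2^\Z\ra$. An o-minimal $\cR$ that is not polynomially bounded defines $\exp$ \cite{Mil94}. It then has non-zero flat germs, so $\D_1(\cR)$ is not Noetherian. The polynomially bounded case is the difficult one. There, Miller \cite{Mil95} proved that a germ in $\D_n(\cR)$ is determined by its Taylor series. Bierstone and Milman \cite{BM} proved resolution of singularities and the descending chain condition for zero sets. Nowak \cite{Now} proved that formal divisibility implies divisibility. Weierstrass division, however, can fail \cite{ElS}, and with it the classical proof of Noetherianity. It also fails for quasianalytic Denjoy--Carleman classes \cite{Chi}, which generate polynomially bounded o-minimal structures \cite{RSW}. Whether quasianalytic rings of these two kinds are Noetherian is a long-standing question; see \cite{BM,Thi08,Now}.

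Elkhadiri \cite{Elk} has announced, in connection with Denjoy--Carleman classes, that $\D_m(\cR)$ can fail to be Noetherian for some unspecified $m$. We have not verified that argument and make no use of it. We obtain an explicit ideal, in the least possible number of variables, using only analytic functions. We also show that the Krull dimension can be infinite.\medskip

\textbf{Throughout, `smooth' means $\mathcal C^\infty$, `definable' allows parameters, and}
$$\gamma(s)=(s^4,s^6,s^7),\qquad f_1=x_2^2-x_1^3,\qquad f_2=x_3^2-x_1^2x_2.$$

The polynomials $f_1,f_2$ generate the ideal of the curve $\gamma$ in the ring of formal power series. Here is our main result.

\begin{theorem}\label{main}
There are entire functions $h_{l,i}:\R^3\to\R$, for $l\ge1$ and $i=1,2$, with the following property. Put
$$g_l=f_1h_{l,1}+f_2h_{l,2},\qquad \G=\la\overline\R,(g_l|_{[-1,1]^3})_{l\ge 1}\ra,\qquad \WG=\la\G,2^\Z\ra,$$
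and let $\cR$ be a reduct of $\WG$ that expands $\overline\R$.
\begin{enumerate}
\item If $\cR$ defines $g_1|_{[-1,1]^3}$, then the ideal $\{F\in\D_3(\cR):F\circ\gamma=0\}$ is not finitely generated, and $\D_n(\cR)$ is not Noetherian for any $n\ge3$.
\item If $\cR$ expands $\G$, then $\D_n(\cR)$ has infinite Krull dimension for every $n\ge3$.
\end{enumerate}
\end{theorem}

\begin{remark}$ $
\begin{enumerate}
\item The structure $\G$ is a reduct of $\R_{an}$. So it is o-minimal and polynomially bounded, and its definable smooth functions are analytic \cite{DM}. The structure $\WG$ is d-minimal \cite{Mil05}.
\item Functions $h_{l,i}$ with random Taylor coefficients work with probability one (Lemma \ref{generic}).
\item Behind the theorem is a restriction on the smooth functions that $\WG$ introduces (Theorem \ref{monomial}). For instance, for every $m\ge 1$, the equation $f_1H_1+f_2H_2=g_1^m$ has entire solutions, but it has no definable smooth solution near $0$.
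\end{enumerate}
\end{remark}

Section \ref{sec-examples} contains two complements. The first treats the other kind of quasianalytic rings, by an independent argument.

\begin{theorem}\label{DC}
There is a quasianalytic Denjoy--Carleman class, closed under differentiation, whose ring of germs at $0\in\R^n$ is not Noetherian for any $n\ge2$.
\end{theorem}

The second, which follows from work of Nowak and Valabrega, shows that Theorem \ref{main} is sharp.

\begin{prop}\label{two}
If $\cR$ is o-minimal and polynomially bounded, then $\D_1(\cR)$ and $\D_2(\cR)$ are Noetherian.
\end{prop}

\noindent\textbf{Strategy of the proof.}
It helps to look first at a curve for which nothing goes wrong.

\begin{example}
If a smooth function $g$ vanishes on the $x_1$-axis, then
$$g=x_2\,\frac{g(x)-g(x_1,0,x_3)}{x_2}+x_3\,\frac{g(x_1,0,x_3)}{x_3},$$
and the two quotients are smooth and definable from $g$. This formula uses the map $x\mapsto(x_1,0,x_3)$, which fixes the curve and sends the whole surface $x_3=0$ onto it. Weierstrass division gives a similar formula for $\gamma$. But that formula evaluates $g$ at the points $(x_1,\pm x_1^{3/2},x_3)$, which are not real when $x_1<0$.
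\end{example}

Suppose that $g_1=f_1H_1+f_2H_2$ with $H_1,H_2$ smooth and definable. We differentiate $H_1,H_2$ with respect to the function $g_1$, by applying derivations of the field $\R$ to Taylor coefficients. This yields a linear operator that solves the same equation for other left-hand sides $G$. It only evaluates $G$ and its derivatives at finitely many real points $y$, depending on $x$. We show that the coordinates of these points are roots of hyperbolic polynomials, that is, of monic polynomials over $\R[[x]]$ all of whose roots are real. Three blow-ups then show that a multivalued map $x\mapsto y$ of this kind is close to the identity to first order wherever it fixes $\gamma$ (Proposition \ref{rigid}). So it cannot send a surface onto $\gamma$ there. A divisibility argument shows that some such surface is needed (Proposition \ref{nooperator}).

Our genericity condition is a version of Le Gal's strong transcendence \cite{LeG}, which was used to prove non-definability results in \cite{JKLS}. The use of derivations and of nonsingular systems to study definable closure follows Wilkie \cite{Wil96,Wil08} and Jones--Wilkie \cite{JW}. Hyperbolic polynomials entered quasianalytic division in \cite{Chi}, and their behavior under blow-ups was studied in \cite{KP}. The choice of $\gamma$ was suggested by Arf's theory of multiplicity sequences \cite{Arf}.\medskip

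\noindent\emph{Structure of the paper.}
Section \ref{sec-prel} sets up a field of generalized power series and chooses the functions $h_{l,i}$. Section \ref{sec-proof} is devoted to Theorem \ref{main}. Section \ref{sec-examples} contains the proofs of Theorem \ref{DC} and Proposition \ref{two}, followed by some questions.

\section{Preliminaries}\label{sec-prel}

We write $\cO=\R[[x_1,x_2,x_3]]$, $\mathfrak m$ for its maximal ideal, and $I=(f_1,f_2)\cO$. A smooth germ at $0$ and its Taylor series are denoted by the same letter. Partial derivatives are written $F^{(\alpha)}$.

Let $K=\R((t^\R))$ be the field of series $\sum c_rt^r$ with well-ordered support, where $t$ is a positive infinitesimal. Every $F\in\cO$ can be evaluated at every infinitesimal point of $K^3$. An \emph{arc} is a point of $(t\R[t])^3$. A \emph{test point} is a point $\eta+(t^{r_1},t^{r_2},t^{r_3})$, where $\eta$ is an arc, the $r_j$ are positive, and $1,r_1,r_2,r_3$ are linearly independent over $\Q$.

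A derivation $\partial$ of the field $\R$ acts coefficientwise on $\cO$ and on $K$. For $F\in\cO$ and infinitesimal $\eta\in K^3$, we have
\begin{equation}\label{chain}
\partial(F(\eta))=(\partial F)(\eta)+\nabla F(\eta)\cdot\partial\eta .
\end{equation}

\begin{fact}[{\cite[Section 2]{DMM}}]\label{hahn}
If restricted analytic functions are evaluated by Taylor expansion at the standard part of the argument, then $K$ is an elementary extension of $\R_{an}$.
\end{fact}

\begin{fact}[Gabrielov \cite{Gab}]\label{gab}
Consider a family of functions analytic near $[-1,1]^n$ that is closed under partial derivatives. In the expansion of $\overline\R$ by their restrictions to $[-1,1]^n$, every definable set is existentially definable.
\end{fact}

The next fact is needed only to include $2^\Z$ in Theorem \ref{main}.

\begin{fact}[{Miller \cite[Section 8.6]{Mil05}}]\label{powers}
Let $\cR$ be a reduct of $\R_{an}$ expanding $\overline\R$, and let $\mathcal M\succeq\cR$. Let $\Gamma$ be a subgroup of $M^{>0}$ containing $2$, such that every element of $M^{>0}$ is uniquely a product of an element of $\Gamma$ and an element of $[1,2)$. Then $\la\mathcal M,\Gamma\ra\succeq\la\cR,2^\Z\ra$.
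\end{fact}

\begin{lemma}\label{generic}
There are entire functions $h_{l,i}:\R^3\to\R$ with the following property. Let $p,r\in\N$, and let $a_1,\dots,a_m\in\R^3$ be distinct. List as $\mathbf j\in\R^d$ all the values $h_{l,i}^{(\alpha)}(a_\nu)$ with $l\le p$, $i\le2$, $|\alpha|\le r$ and $\nu\le m$. Then $\Q(a_1,\dots,a_m,\mathbf j)$ has transcendence degree at least $d$.
\end{lemma}
\begin{proof}
Let $h_{l,i}=\sum_\alpha\lambda_{l,i,\alpha}x^\alpha/\alpha!$, where the coefficients $\lambda$ are independent and uniformly distributed in $[0,1]$. If the property fails, then some tuple $(a,\mathbf j)$ lies in an algebraic set $Z\sub\R^{3m+d}$ defined over $\Q$, with $\dim Z<d$. There are countably many choices of $(p,r,m,Z)$. For each of them the bad $\lambda$ form a $\sigma$-compact set, and we show that this set is null.

Fix all coefficients except those with $l\le p$ and $|\alpha|\le m(r+1)$, and call the latter $\lambda'$. By Hermite interpolation, $(a,\lambda')\mapsto(a,\mathbf j)$ is a submersion where the $a_\nu$ are distinct. So the preimage of $Z$ is a finite union of manifolds of codimension greater than $3m$. Its projection to the $\lambda'$-space is therefore null. Now apply Fubini's theorem.
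\end{proof}

We fix such functions, and define $g_l$, $\G$ and $\WG$ as in Theorem \ref{main}. Let $K_0$ be the definable closure of $\R\cup t^\R$ in $K$, in the language of $\G$. By definable choice, $\G\preceq K_0\preceq K$ in that language.

\begin{lemma}\label{test}
Let $\xi$ be a test point. Evaluation at $\xi$ is injective on $\cO$. If $H$ is the Taylor series of a germ in $\D_3(\WG)$, then $H(\xi)\in K_0$.
\end{lemma}
\begin{proof}
If $F\ne0$, then $F(\eta+u)\in\R[[t,u]]$ is non-zero. Substituting $u_j=t^{r_j}$ sends distinct monomials to distinct powers of $t$. This proves injectivity.

By Fact \ref{powers}, $\la K_0,2^\Z t^\R\ra\succeq\WG$. So the germ has a value $b\in K_0$ at $\xi$. Taylor's estimates transfer to this extension, and give $|b-H(\xi)|<t^N$ for all $N\in\N$. Hence $b=H(\xi)$.
\end{proof}

\begin{lemma}\label{curve}
The ideal $I$ is the kernel of $F\mapsto F\circ\gamma$. In particular it is prime, the fraction field of $\cO/I$ is $\R((s))$, and $f_1,f_2$ are coprime in $\cO$.
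\end{lemma}
\begin{proof}
By Weierstrass division, $\cO/I$ is generated over $\R[[x_1]]$ by $1,x_2,x_3,x_2x_3$. Their images $1,s^6,s^7,s^{13}$ form a basis of $\R((s))$ over $\R((s^4))$. Coprimality follows from $\dim\cO/I=1$.
\end{proof}

We will detect Krull dimension by the following standard argument; compare \cite{CL}.

\begin{lemma}\label{krull}
Let $b_1,\dots,b_p$ be elements of a commutative ring $B$. Suppose that $b^\kappa\notin(b_1^{\kappa_1+1},\dots,b_p^{\kappa_p+1})$ for all $\kappa\in\N^p$. Then $\dim B\ge p$.
\end{lemma}
\begin{proof}
For $p=0$, the hypothesis says that $B\ne0$. For $p>0$, let
$$\mathfrak b=b_pB+\{c: b_p^mc=0\text{ for some }m\}.$$
The elements $b_1,\dots,b_{p-1}$ satisfy the hypothesis in $B/\mathfrak b$, because a counterexample multiplied by a power of $b_p$ would be a counterexample in $B$. By induction, $\dim B/\mathfrak b\ge p-1$. If a minimal prime of $B$ contains $b_p$, then $b_p^mc=0$ for some $m$ and some $c$ outside that prime. So no minimal prime contains $\mathfrak b$, and $\dim B\ge p$.
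\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

Subsections \ref{sec-vary} and \ref{sec-hyp} are independent of each other. They are combined in Subsection \ref{sec-end}.

\subsection{Towards linearization}\label{sec-vary}

Let $J_N$ be the ideal $(x_1,x_2,x_3)^N(f_1,f_2)$ of $\Q[x]$.

\begin{defn}
A \emph{constraint} is a finite set $\Sigma$ of real numbers and of pairs $(l',a)$, with $l'\ge1$ and $a\in\R^3$. Let $G\in\Q[x]$. A derivation $\partial$ of $\R$ is a \emph{$\Sigma$-variation of $g_l$ by $G$} if:
\begin{enumerate}
\item[(i)] $\partial g_l=G$ in $\cO$,
\item[(ii)] $\partial$ kills the numbers in $\Sigma$,
\item[(iii)] for each $(l',a)\in\Sigma$ other than $(l,0)$, $\partial$ kills the coordinates of $a$ and all Taylor coefficients of $g_{l'}$ at $a$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{variations}
For all $\Sigma$ and $l$, there is $N$ such that $g_l$ has a $\Sigma$-variation by every $G\in J_N$.
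\end{lemma}
\begin{proof}
We may assume that $(l,0)\in\Sigma$. Form an indexed family of reals from the numbers in $\Sigma$, the coordinates of the points $a$ occurring in $\Sigma$, and all values $h_{l',i}^{(\alpha)}(a)$ with $l'$ and $a$ occurring in $\Sigma$. The \emph{defect} of a finite subfamily is its size minus its transcendence degree. The defect increases weakly with the subfamily, and by Lemma \ref{generic} it is bounded. Take a finite subfamily of maximal defect. The remaining members are algebraically independent over it.

Choose $N$ so that this subfamily omits all $h_{l,i}^{(\alpha)}(0)$ with $|\alpha|\ge N$. Then there are derivations of $\R$ that take arbitrary values on these members and kill all other members of the family. If $G=f_1q_1+f_2q_2$ with $q_i\in(x)^N\Q[x]$, choose such a derivation with $\partial h_{l,i}=q_i$.
\end{proof}

\begin{defn}
Let $Y$ be a tuple of variables. A \emph{point functional} is a linear form on $K[Y]$ given by a finite sum
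$$\Lambda(\Pi)=\sum_ib_i\,\Pi^{(\alpha_i)}(y_i),$$
where the $b_i$ and the coordinates of the $y_i$ lie in $K$. It is \emph{over $K_0$} if they lie in $K_0$.
\end{defn}

\begin{lemma}\label{first}
For all $b\in K_0$ and $l\ge1$, there are a constraint $\Sigma$ and a point functional $\Lambda$ over $K_0$, such that $\partial b=\Lambda(G)$ whenever $\partial$ is a $\Sigma$-variation of $g_l$ by $G$.
\end{lemma}
\begin{proof}
By Fact \ref{gab}, $b$ is the unique solution $X_0\in K$ of a formula
$$\exists X_1\dots\exists X_p\ \psi(\mu,X_0,\dots,X_p).$$
Here $\mu$ is a tuple from $t^\R$, and $\psi(W,X)$ is quantifier-free in real constants and the restricted functions $g_{l'}^{(\alpha)}$. Choose a witness $c=(b,c_1,\dots,c_p)$ in $K_0$.

After adding variables and passing to a disjunct, $\psi$ is a conjunction of conditions $F=0$ and $F>0$ with $F\in\mathcal A$. Here $\mathcal A$ is the $\R$-algebra generated by $W$, $X$ and all $g_{l'}^{(\alpha)}(X_\tau)$, for finitely many indices $l'$ and triples $X_\tau$ of variables from $X$. We may also assume that $\psi$ implies $X_\tau\in[-1,1]^3$ for each of these triples. Note that $\mathcal A$ is closed under partial derivatives.

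Let $\mathfrak P=\{F\in\mathcal A:F(\mu,c)=0\}$. Write $dF$ for the differential of $F$ with respect to $X$ at $(\mu,c)$. Choose $F_1,\dots,F_k\in\mathfrak P$ such that the $dF_j$ form a basis of the span of $\{dF:F\in\mathfrak P\}$. Near $c$, the equations $F_j(\mu,X)=0$ define a manifold $Z$ over $K$.\medskip

\noindent\textbf{Claim.} \emph{Every $F\in\mathfrak P$ vanishes on $Z$ near $c$.}
\begin{proof}[Proof of Claim]
Let $\Delta\in\mathcal A$ be a $k\times k$ minor of $(\partial F_j/\partial X_i)$ that is non-zero at $(\mu,c)$. Cramer's rule gives vector fields $D_1,\dots,D_{p+1-k}$ in the $X$-directions, with coefficients in $\mathcal A$, that kill every $F_j$ and are independent where $\Delta\ne0$. By the choice of the $F_j$, we have $D_i\mathfrak P\sub\mathfrak P$. So all iterated derivatives $D_{i_1}\cdots D_{i_q}F$ vanish at $(\mu,c)$.

These derivatives lie in a polynomial ring over the ring of functions analytic near a compact cube. That ring is Noetherian \cite{Fri}, so finitely many of the derivatives generate the same ideal in it as all of them. Now consider a real point with all $X_\tau\in[-1,1]^3$, at which $\Delta\neq0$, and at which the $F_j$ and these finitely many derivatives vanish. Keep $W$ fixed. The restriction of $F$ to the manifold $F_1=\dots=F_k=0$ is analytic and flat at this point, so it vanishes nearby. This is a first-order statement about $\R_{an}$, and it transfers to $K$.
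\end{proof}

By the claim, $\psi(\mu,X)$ holds on $Z$ near $c$, so $X_0=b$ there. Hence $dX_0=\sum_j\beta_j\,dF_j$ for some $\beta_j$. As the $dF_j$ are independent and have entries in $K_0$, the $\beta_j$ lie in $K_0$.

Write each $F_j$ as a real polynomial in the generators of $\mathcal A$. Let $\Sigma$ consist of the coefficients of these polynomials, and of the pairs $(l',a)$ with $l'$ as above and $a$ the standard part of some $c_\tau$. Let $\partial$ be a $\Sigma$-variation of $g_l$ by $G$. By \eqref{chain}, the difference
$$\partial\big(g_{l'}^{(\alpha)}(c_\tau)\big)-\nabla g_{l'}^{(\alpha)}(c_\tau)\cdot\partial c_\tau$$
equals $G^{(\alpha)}(c_\tau)$ if $l'=l$ and $c_\tau$ is infinitesimal, and equals $0$ otherwise. Also $\partial\mu=0$. Applying $\partial$ to $F_j(\mu,c)=0$ therefore gives $dF_j(\partial c)+\Lambda_j(G)=0$, where $\Lambda_j$ is a point functional over $K_0$ that depends on neither $\partial$ nor $G$. Take $\Lambda=-\sum_j\beta_j\Lambda_j$.
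\end{proof}

\begin{cor}\label{higher}
Let $b\in K_0$ and $l_1,\dots,l_n\ge1$, and let $Y_1,\dots,Y_n$ be triples of variables. There are a constraint $\Sigma$ and a point functional $\Lambda$ over $K_0$, such that
$$\partial_n\cdots\partial_1b=\Lambda\big(G_1(Y_1)\cdots G_n(Y_n)\big)$$
whenever each $\partial_\nu$ is a $\Sigma$-variation of $g_{l_\nu}$ by $G_\nu$.
\end{cor}
\begin{proof}
By induction, $\partial_{n-1}\cdots\partial_1b=\sum_ib_i\Pi^{(\alpha_i)}(y_i)$, where $\Pi=\prod_{\nu<n}G_\nu(Y_\nu)$. Since $\Pi$ has rational coefficients, applying $\partial_n$ gives
$$\sum_i\Big(\partial_nb_i\cdot\Pi^{(\alpha_i)}(y_i)+b_i\nabla\Pi^{(\alpha_i)}(y_i)\cdot\partial_ny_i\Big).$$
Apply Lemma \ref{first} to the $b_i$ and to the coordinates of the $y_i$, and take the union of all constraints involved.
\end{proof}

\subsection{Hyperbolic polynomials}\label{sec-hyp}

\begin{defn}
A monic polynomial $P\in\cO[\theta]$ is \emph{hyperbolic} if $P(\eta,\theta)$ splits over $K$ for every arc $\eta$.
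\end{defn}

By transfer from $\R$, the split monic polynomials of a given degree over $K$ form a closed set. Every arc is a limit of test points. So $P$ is hyperbolic as soon as it splits at every test point.

For $e\in\{1,2,3\}$, let $\pi_e$ be the blow-up chart that fixes $x_e$ and multiplies the other two coordinates by $x_e$. The next lemma is well known for analytic coefficients; see \cite{KP}.

\begin{lemma}\label{blow}
Let $P$ be hyperbolic, and let $m$ be the multiplicity of $0$ as a root of $P(0,\theta)$. Then
$$P(\pi_e(x),x_e\theta)=x_e^m\,U(x,\theta)\,P'(x,\theta),$$
where $P'$ is hyperbolic of degree $m$, $U\in\cO[\theta]$ and $U(0,0)\ne0$. If $m=\deg P$, then $U=1$.
\end{lemma}
\begin{proof}
By Hensel's lemma, we may assume that $P=\theta^m+a_1\theta^{m-1}+\dots+a_m$ with all $a_j\in\mathfrak m$. The sum $\sigma$ of the squares of the roots lies in $\mathfrak m$, and $\sigma(tv)\ge0$ for all $v\in\R^3$. So $\sigma$ has no linear part. Hence all roots of $P(tv,\theta)$ are $O(t)$, and $a_j(tv)=O(t^j)$. As $v$ is arbitrary, $a_j\in\mathfrak m^j$.

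Thus $P'=x_e^{-m}P(\pi_e(x),x_e\theta)$ is a monic polynomial over $\cO$. It splits at every arc $\eta$ with $\eta_e\ne0$, and so, by continuity, at every arc.
\end{proof}

The following proposition is the reason for our choice of $\gamma$. Informally, it says that if a root of a hyperbolic polynomial vanishes along $\gamma$, then its gradient tends to $0$ along $\gamma$. The \emph{initial form} of a series in some variables is its non-zero homogeneous part of lowest degree in those variables.

\begin{prop}\label{rigid}
Let $P$ be hyperbolic. The initial form in $(u,\theta)$ of $P(\gamma(s)+u,\theta)$ is
$$c\,\big(\theta^m+sB(u,\theta)\big),$$
for some $m\ge 0$, some $c\in\R((s))^\times$, and some form $B$ of degree $m$ over $\R[[s]]$.
\end{prop}
\begin{proof}
Apply Lemma \ref{blow} three times, with $e=1,2,3$ in this order. The curve $\gamma$ lifts successively to
$$(s^4,s^2,s^3),\qquad(s^2,s^2,s),\qquad(s,s,s).$$
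In terms of the original coordinates, $\theta$ is divided successively by $x_1$, $x_2/x_1$ and $x_3/x_2$. The final coordinates ar$$w=\Big(\frac{x_1^2}{x_3},\ \frac{x_2^2}{x_1x_3},\ \frac{x_3}{x_2}\Big),\qquad\vartheta=\frac\theta{x_3}.$$
Put $z=w_3$ and $v=(w_1-w_3,w_2-w_3)$, so that the curve is $z=s$, $v=0$. We obtain
\begin{equation}\label{factor}
P(x,x_3\vartheta)=E(z,v,\vartheta)\,P_0(z,v,\vartheta),
\end{equation}
where $P_0$ is hyperbolic and $E$ is a monomial in $w$ times a unit. In particular, $E(z,0,0)\ne0$.\medskip

\noindent\textbf{Claim.} \emph{The initial form of $P_0$ in $(v,\vartheta)$ is $c_0(z)\,\Phi(z;v,\vartheta)$, where $c_0\ne0$ and $\Phi$ is a form over $\R[[z]]$ that is monic in $\vartheta$.}
\begin{proof}[Proof of Claim]
Apply Lemma \ref{blow} repeatedly in the chart $(z,v)\mapsto(z,zv)$. This gives hyperbolic polynomials $P_n$ and units $U_n$ with
$$P_0(z,z^nv,z^n\vartheta)=z^{k_n}U_nP_n.$$
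The degrees of the $P_n$ do not increase. Fix $n$ from which on they are constant, equal to $m$, and write $P_n=\vartheta^m+\sum_ja_j(z,v)\vartheta^{m-j}$. For every $q$ we have $P_{n+q}=z^{-qm}P_n(z,z^qv,z^q\vartheta)$. So $z^{qj}$ divides $a_j(z,z^qv)$ for every $q$, which forces $a_j\in(v)^j$.

Hence the initial form $\Phi$ of $P_n$ has degree $m$ and is monic in $\vartheta$. Multiplying by a unit, or scaling $(v,\vartheta)$ by $z^n$, changes an initial form only by a factor in $\R((z))^\times$.
\end{proof}

Now substitute $x_j=\gamma_j(s)(1+\epsilon_j)$ in \eqref{factor}. Each $w_i$ becomes $s$ times a Laurent monomial in the $1+\epsilon_j$. So
$$z=s\,(1+O(\epsilon)),\qquad v=s\,(\ell(\epsilon)+O(\epsilon^2)),$$
where $\ell$ is a pair of linear forms with integer coefficients. The initial form of \eqref{factor} in $(\epsilon,\vartheta)$ is therefore a non-zero multiple of $\Phi(s;s\ell(\epsilon),\vartheta)$. Finally, $\theta=s^7(1+\epsilon_3)\vartheta$ and $\epsilon_j=u_j/\gamma_j(s)$. So the initial form in $(u,\theta)$ is a non-zero multiple of $\Phi(s;s^8\ell(\epsilon),\theta)$. Each $s^8\epsilon_j$ lies in $s\R[s]u_j$, and the result follows.
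\end{proof}

\begin{cor}\label{isolated}
Let $P_j\in\cO[y_j]$ be hyperbolic, for $j=1,2,3$. There are $M\in\N$ and $w\in\cO[y_1,y_2,y_3]$ with $w(x,x)\notin I$, such that
$$w\,f_i(x)^M\in\big(P_1,P_2,P_3,f_1(y),f_2(y)\big),\qquad i=1,2.$$
\end{cor}
\begin{proof}
Let $S=\cO[y]/(f_1(y),f_2(y))$, and let $\mathfrak q$ be its ideal generated by the $x_j-y_j$. Then $S/\mathfrak q=\cO/I$ and $f_i(x)\in\mathfrak q$. By Lemma \ref{curve}, $\mathfrak q$ is prime with residue field $k=\R((s))$. It suffices to show that $\mathfrak q^MS_{\mathfrak q}\sub(P_1,P_2,P_3)S_{\mathfrak q}$ for some $M$.

Define $\rho:S_{\mathfrak q}\to k[[u]]$ by $x\mapsto\gamma(s)+u$ and $y\mapsto\gamma(s)$. This local homomorphism is an isomorphism on residue fields, and it sends the generators $x_j-y_j$ of the maximal ideal to the $u_j$. So it induces an isomorphism of associated graded rings.

Apply Proposition \ref{rigid} to the hyperbolic polynomial $\pm P_j(x,x_j-\theta)$, and set $\theta=u_j$. We find that the initial form of $\rho(P_j)$ is
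$$c_j\big(u_j^{m_j}+sB_j(u)\big),$$
with $c_j\ne0$ and $B_j$ a form over $\R[[s]]$. These three forms have no common zero $u\ne0$ over the algebraic closure of $k$. Indeed, we could scale such a zero so that its coordinates are integral and some $u_j$ is a unit, and then the $j$-th form would not vanish. By the Nullstellensatz, they generate all forms of some degree $M$. Hence $\mathfrak q^M\sub(P_1,P_2,P_3)+\mathfrak q^{M+1}$ in $S_{\mathfrak q}$, and Nakayama's lemma applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec-end}

Fix $n\ge1$, and let $Y=(Y_1,\dots,Y_n)$, where $Y_\nu=(Y_{\nu1},Y_{\nu2},Y_{\nu3})$. Let $\J_N$ be the ideal of $\Q[Y]$ spanned by the products $G_1(Y_1)\cdots G_n(Y_n)$ with all $G_\nu\in J_N$. For $\Pi\in\cO[Y]$, let $\Pi^\circ\in\cO$ be the result of substituting $x$ for every $Y_\nu$. The case $n=1$ is enough for Theorem \ref{main}(1).

\begin{prop}\label{nooperator}
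There are no $N_0\in\N$ and $\Q$-linear map $T=(T_1,T_2):\J_{N_0}\to\cO^2$ such that:
\begin{enumerate}
\item[(i)] $f_1T_1(\Pi)+f_2T_2(\Pi)=\Pi^\circ$ for all $\Pi\in\J_{N_0}$,
\item[(ii)] for each test point $\xi$, there are $N\ge N_0$ and point functionals $\Lambda_1,\Lambda_2$, with $T_i(\Pi)(\xi)=\Lambda_i(\Pi)$ for all $\Pi\in\J_N$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume that $T$ exists. Let $L$ be the fraction field of $\cO$, and extend $T$ linearly to $L\otimes_\Q\J_{N_0}\sub L[Y]$. Then (i) still holds. For each of the $3n$ variables $y=Y_{\nu j}$, and $N\ge N_0$, put
$$\mathfrak a_{y,N}=\{P\in L[y]:T(P\Pi)=0\text{ for all }\Pi\in\J_N\}.$$
These are ideals of $L[y]$, and they increase with $N$. After increasing $N_0$, we may assume that they do not depend on $N$, and we write $\mathfrak a_y$. Let $\J=\cO\otimes_\Q\J_{N_0}$. This is an ideal of $\cO[Y]$, and $T(\J)\sub\cO^2$.\medskip

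\noindent\textbf{Claim.} \emph{The ideal $\mathfrak a_y$ is generated by a hyperbolic polynomial $P_y\in\cO[y]$, and $P_y^\circ=0$.}
\begin{proof}[Proof of Claim]
Let $\xi$ be a test point, and take $N,\Lambda_1,\Lambda_2$ from (ii). By Lemma \ref{test}, evaluation at $\xi$ embeds $L$ in $K$. The ideal $\mathfrak a_{y,N}$ is defined by linear equations over $L$ in the coefficients of $P$. So its $K$-span is the set of solutions of these equations over $K$, namely
$$\{P\in K[y]:\Lambda_1(P\Pi)=\Lambda_2(P\Pi)=0\text{ for all }\Pi\in\J_N\}.$$
This set contains a power of $\prod(y-a)$, where $a$ runs over the $y$-coordinates of the points occurring in $\Lambda_1,\Lambda_2$. Hence $\mathfrak a_y\ne0$, and its monic generator $P_y$ splits over $K$ at every test point. By (i), $P_y^\circ\Pi^\circ=0$ for all $\Pi\in\J_{N_0}$. So $P_y^\circ=0$, and in particular $d=\deg P_y\ge1$.

It remains to show that $P_y\in\cO[y]$. Consider the $\cO$-linear map
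$$\phi:\J\to\cO^{2d},\qquad\phi(\Pi)=\big(T(\Pi),T(y\Pi),\dots,T(y^{d-1}\Pi)\big).$$
Since $T(P_y\Pi)=0$, we see that $\phi(\Pi)=0$ implies $\phi(y\Pi)=0$. So multiplication by $y$ induces an endomorphism of the finitely generated $\cO$-module $\phi(\J)$. By the Cayley--Hamilton theorem, $\mathfrak a_y$ contains a monic polynomial over $\cO$. As $\cO$ is integrally closed, its monic factor $P_y$ lies in $\cO[y]$.
\end{proof}

Let $\mathfrak h$ be the ideal of $\cO[Y]$ generated by the $P_y$. Then $T$ vanishes on $\mathfrak h\J$, and $\Pi^\circ=0$ for $\Pi\in\mathfrak h$. Apply Corollary \ref{isolated} to each triple $Y_\nu$. Let $w$ be the product of the resulting $n$ elements and of $(Y_{11}\cdots Y_{n1})^{N_0}$. Since $I$ is prime, $w^\circ\notin I$. Moreover, there are $M\in\N$ and $\Pi_1,\Pi_2\in\J$ with
$$\Pi_i\equiv w\,f_i(x)^M\pmod{\mathfrak h},\qquad i=1,2.$$
It follows that
$$f_1^M\,T(w\Pi_2)=T(\Pi_1\Pi_2)=f_2^M\,T(w\Pi_1).$$
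Since $f_1$ and $f_2$ are coprime, $T(\Pi_1\Pi_2)=(f_1f_2)^M(\tau_1,\tau_2)$ for some $\tau_1,\tau_2\in\cO$. On the other hand, $(\Pi_1\Pi_2)^\circ=(w^\circ)^2(f_1f_2)^M$. By (i),
$$(w^\circ)^2=f_1\tau_1+f_2\tau_2\in I,$$
a contradiction.
\end{proof}

\begin{theorem}\label{monomial}
For all $p\ge1$ and $\kappa\in\N^p$, the germ $g^\kappa=g_1^{\kappa_1}\cdots g_p^{\kappa_p}$ does not lie in the ideal of $\D_3(\WG)$ generated by
$$f_1,\ f_2,\ g_1^{\kappa_1+1},\ \dots,\ g_p^{\kappa_p+1}.$$
\end{theorem}
\begin{proof}
This is clear for $\kappa=0$. So let $n=|\kappa|\ge1$, and let $l_1,\dots,l_n$ be a list in which each $l$ occurs $\kappa_l$ times. Suppose that
\begin{equation}\label{relation}
g^\kappa=f_1H_1+f_2H_2+E_1+\dots+E_p,
\end{equation}
with $H_i\in\D_3(\WG)$ and $E_l\in g_l^{\kappa_l+1}\D_3(\WG)$. We read this as an identity in $\cO$.

Let $\xi$ be a test point. By Lemma \ref{test}, the values $H_i(\xi)$ and $E_l(\xi)$ lie in $K_0$. Let $\Sigma_\xi$ be a constraint containing those given by Corollary \ref{higher} for these values, the finitely many coefficients of $\xi$, and the pairs $(l,0)$ for $l\le p$.

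Suppose that each $\partial_\nu$ is a $\Sigma_\xi$-variation of $g_{l_\nu}$ by $G_\nu$, and put $\bar\partial=\partial_n\cdots\partial_1$. Each $\partial_\nu$ kills $f_1,f_2,G_1,\dots,G_n$, as well as the $g_l$ with $l\le p$ and $l\ne l_\nu$. By Leibniz's rule,
$$\bar\partial(g^\kappa)=\kappa!\,G_1\cdots G_n\qquad\text{and}\qquad\bar\partial E_l\in g_l\,\cO.$$
Note that $g_l\ne0$, by Lemma \ref{variations}. Define
$$S_i=\frac1{\kappa!}\Big(\bar\partial H_i+\sum_{l\le p}h_{l,i}\,\frac{\bar\partial E_l}{g_l}\Big)\in\cO,\qquad i=1,2.$$
Applying $\bar\partial$ to \eqref{relation} gives $f_1S_1+f_2S_2=G_1\cdots G_n$. Each $\partial_\nu$ kills $\xi$, so by \eqref{chain} it commutes with evaluation at $\xi$. Hence Corollary \ref{higher} gives point functionals $\Lambda_i^\xi$, independent of the $\partial_\nu$ and $G_\nu$, with
\begin{equation}\label{Si}
S_i(\xi)=\Lambda_i^\xi\big(G_1(Y_1)\cdots G_n(Y_n)\big).
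\end{equation}

Fix one test point $\xi_0$. By Lemma \ref{variations}, there is $N_0$ such that the required $\Sigma_{\xi_0}$-variations exist for all $G_1,\dots,G_n\in J_{N_0}$. So by \eqref{Si}, for each $\Pi\in\J_{N_0}$ there is $T_i(\Pi)\in\cO$ with $T_i(\Pi)(\xi_0)=\Lambda_i^{\xi_0}(\Pi)$. It is unique by Lemma \ref{test}. Therefore $T_i$ is $\Q$-linear, and
$$T_i\big(G_1(Y_1)\cdots G_n(Y_n)\big)=S_i$$
for every choice of the variations. This gives condition (i) of Proposition \ref{nooperator}.

For any test point $\xi$, Lemma \ref{variations} gives $N\ge N_0$ such that $(\Sigma_{\xi_0}\cup\Sigma_\xi)$-variations exist for all $G_1,\dots,G_n\in J_N$. Then \eqref{Si} gives condition (ii). This contradicts Proposition \ref{nooperator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\ge3$, restriction maps $\D_n(\cR)$ onto $\D_3(\cR)$. So we only need to consider $\D=\D_3(\cR)$, which is a subring of $\D_3(\WG)$. Part (2) follows from Theorem \ref{monomial} and Lemma \ref{krull}.

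For (1), let $\mathfrak p=\{F\in\D:F\circ\gamma=0\}$, and take $F\in\mathfrak p$. If a smooth definable germ vanishes on a coordinate plane, then its quotient by that coordinate is again smooth and definable. Since $(x_1,f_1,f_2)=(x_1,x_2^2,x_3^2)$, we can therefore write
$$F=c_0+c_1x_2+c_2x_3+c_3x_2x_3+x_1F'+f_1A_1+f_2A_2,$$
with $c_i\in\R$ and $F',A_1,A_2\in\D$. The Taylor series of $F$ lies in $I\sub(x_1,x_2^2,x_3^2)\cO$, so all $c_i$ are zero. Then $F'\in\mathfrak p$, by continuity. Thus
$$\mathfrak p=(f_1,f_2)\D+x_1\mathfrak p.$$
If $\mathfrak p$ were finitely generated, Nakayama's lemma would give $\mathfrak p=(f_1,f_2)\D$. But $g_1\in\mathfrak p$, and $g_1\notin(f_1,f_2)\D$ by Theorem \ref{monomial}.
\end{proof}

\section{Further examples}\label{sec-examples}

In this section we prove Theorem \ref{DC} and Proposition \ref{two}, and list some questions.

Let $1=m_1\le m_2\le\cdots$ be real numbers with $m_k\le k$, and put $M_k=m_1\cdots m_k$ and $M_0=1$. The Denjoy--Carleman ring $\E_n(M)$ consists of the smooth germs $F$ at $0\in\R^n$ for which there are a constant $C$ and a neighborhood of $0$ on which
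$$|F^{(\alpha)}|\le C^{|\alpha|+1}|\alpha|!\,M_{|\alpha|}\qquad\text{for all }\alpha.$$

\begin{fact}[{see \cite{Thi08}}]\label{DCfact}
The ring $\E_n(M)$ is local and closed under differentiation. The $N$-th power of its maximal ideal consists of the germs of order at least $N$. It is quasianalytic if and only if $\sum_k1/(km_k)=\infty$.
\end{fact}

For $F$ smooth on $Q=[-1,1]^2$, let
$$\|F\|_M=\sup_\alpha\,\sup_Q\,\frac{|F^{(\alpha)}|}{|\alpha|!\,M_{|\alpha|}},$$
and let $\|F\|$ be this norm for the Gevrey sequence $M_k=k!$. Put $f=x^2+y^8$. Thilliez \cite{Thi01} showed that division by polynomials of this kind loses Gevrey regularity. We need a version of this for polynomial quotients.

\begin{lemma}\label{loss}
For every $B\ge1$, there are $q\in\R[x,y]$, $k\in\N$ and a point $p$ with $0<|p|<1/B$, such that $|\partial_x^kq(p)|>B^{k+1}k!^2\,\|fq\|$.
\end{lemma}
\begin{proof}
Take a smooth function $\chi$ supported in $[1,3]$, with $\chi(2)=1$ and $|\chi^{(k)}|\le C^{k+1}k!^{3/2}$ for all $k$. For small $\delta>0$, let $q_0=\chi(y/\delta)/f$, $p=(0,2\delta)$ and $c=(2\delta)^4$. Then
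$$\|fq_0\|\le C\sup_k\frac{(C/\delta)^k}{k!^{1/2}}\le Ce^{C^2/(2\delta^2)}.$$
Let $k$ be the largest even integer not exceeding $1/(2Bc)$. Then
$$|\partial_x^kq_0(p)|=k!\,c^{-k-2}\ge k!\,(2Bk)^k\ge2^kB^kk!^2.$$
Since $k$ grows like $\delta^{-4}$, the desired inequality holds for $q_0$ once $\delta$ is small.

Multiplication by $f$ is continuous for $\|\cdot\|$, so it remains to approximate $q_0$ by polynomials in this norm. The function $q_0$ is of Gevrey order $3/2$. Multiply it by a compactly supported function of the same order that equals $1$ near $Q$, and convolve with Gaussians. The resulting functions satisfy uniform Gevrey estimates of order $3/2$, and each of their derivatives converges uniformly on $Q$. So they converge to $q_0$ for $\|\cdot\|$. They are entire, so each of them is the $\|\cdot\|$-limit of its Taylor polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DC}]
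We define the $m_k$ in stages, starting from $m_1=1$. Suppose that at stage $j\ge1$ they are defined for $k\le a$, and let $c=M_a/a!\le1$. Apply Lemma \ref{loss} with $B=j/c$, and rescale. We get $q_j$, $k_j$ and $p_j$ with
$$\|fq_j\|=c,\qquad 0<|p_j|<1/j,\qquad|\partial_x^{k_j}q_j(p_j)|>j^{k_j+1}k_j!^2.$$
Choose $b>\max(a,\deg fq_j)$, and put $m_k=k$ for $a<k\le b$. Then $M_k\ge c\,k!$ for all $k\le b$. So $\|fq_j\|_M\le1$, however the sequence continues. Next put $m_k=b$ for $b<k\le a'$, where $a'$ is so large that $\sum_{b<k\le a'}1/(kb)\ge1$. This ends stage $j$. By Fact \ref{DCfact}, the resulting class is quasianalytic.

Since $\E_2(M)$ is a quotient of $\E_n(M)$, it suffices to treat $n=2$. Let $V$ be the closure of $f\,\R[x,y]$ in the Banach space of smooth functions $F$ on $Q$ with $\|F\|_M<\infty$. As $f(p_j)\ne0$, the linear forms
$$\lambda_j(F)=\frac{\partial_x^{k_j}(F/f)(p_j)}{j^{k_j}\,k_j!^2}$$
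are continuous on $V$. Also $|\lambda_j(fq_j)|>j$. By the uniform boundedness principle, there is $F\in V$ for which the sequence $\lambda_j(F)$ is unbounded.

Since $M_k\le k!$ and $p_j\to0$, the germ of $F$ does not lie in $f\,\E_2(M)$. On the other hand, each finite jet of $F$ at $0$ is the jet of a polynomial multiple of $f$, because this is a closed condition. So $F$ lies in $f\,\E_2(M)$ modulo every power of the maximal ideal. By Krull's intersection theorem, $\E_2(M)$ is not Noetherian.
\end{proof}

\subsection{Optimality}

Proposition \ref{two} follows from the next fact, by the argument of Valabrega \cite{Val}.

\begin{fact}[Miller \cite{Mil95}, Nowak \cite{Now}]\label{division}
Let $\cR$ be o-minimal and polynomially bounded. Then the Taylor map embeds $\D_n(\cR)$ in $\R[[x_1,\dots,x_n]]$. One germ divides another in $\D_n(\cR)$ if and only if the same holds for their Taylor series.
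\end{fact}

\begin{proof}[Proof of Proposition \ref{two}]
By Fact \ref{division}, $C=\D_1(\cR)$ is a discrete valuation ring. Expansion in the first variable $x$ embeds $A=\D_2(\cR)$ in the two-dimensional regular local ring $B=C[[x]]$. It induces isomorphisms $A/x^NA\cong B/x^NB$.

Let $J$ be a non-zero ideal of $A$, and let $d$ be a greatest common divisor of its elements in $B$. Then $JB=d\mathfrak a$, where $\mathfrak a$ lies in no prime of height one and so contains some $x^N$. Write $x^Nd=\sum F_ib_i$, with $F_i\in J$ and $b_i\in B$. Replace each $b_i$ by an element of $A$ congruent to it modulo $x^{N+1}$. This gives an element $x^Nd'\in J$, where $d'$ is $d$ times a unit of $B$. As $x^NB\cap A=x^NA$, we have $d'\in A$.

By Fact \ref{division}, $J=d'J'$ for an ideal $J'$ of $A$ that contains $x^N$. Since $A/x^NA$ is Noetherian, $J'$ is finitely generated, and hence so is $J$.
\end{proof}

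\subsection{Open questions}

Our counterexamples use generic functions in one case and an irregular sequence in the other. They leave the following problems unsettled.

\begin{question}\textbf{Classical structures.}
The functions $g_l$ can be varied because their jets are almost algebraically independent. Solutions of algebraic differential equations do not have this property.\smallskip

\emph{Is $\D_n(\cR)$ Noetherian for $\cR=\la\overline\R,\exp|_{[0,1]}\ra$?}
\end{question}

\begin{question}\textbf{Regular sequences.}
The sequence in Theorem \ref{DC} alternates between long stretches of Gevrey growth and of analytic growth.\smallskip

\emph{Is $\E_n(M)$ Noetherian for Denjoy's sequence $m_k=\log(k+e-1)$?}
\end{question}

\begin{question}\textbf{Noetherian expansions.}
The structure $\G$ is a reduct of $\R_{an}$, whose rings of germs are Noetherian.\smallskip

\emph{Does every polynomially bounded o-minimal expansion of $\overline\R$ have a polynomially bounded o-minimal expansion $\cR$ for which all $\D_n(\cR)$ are Noetherian?}
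\end{question}

\end{document}
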